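# Galois monodromy of K3 surfaces in positive characteristic, and cycles on their powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Tate classes on all powers of a K3 surface over any finitely generated field of characteristic $p$. The answer differs from the one in characteristic zero: for every odd $p$ there is a K3 surface with monodromy group $G_2$. Nevertheless the Hodge conjecture implies the Tate conjecture for all these powers. Given the Hodge conjecture for CM abelian varieties, only one class, of codimension two, remains to be proved algebraic. We also prove the Hodge standard conjecture modulo numerical equivalence for all powers of K3 surfaces of Picard number at least 11.

## 1. Introduction

Let $X$ be a K3 surface over a finitely generated field $k$ of characteristic $p>0$, with geometric Picard number $\rho$. We replace $k$ by a finite extension whenever convenient. Fix $\ell\neq p$. Cohomology is geometric, with coefficients in $\overline{\mathbb Q}_\ell$.

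Let $T\subset H^2(X)(1)$ be the orthogonal complement of the divisor classes. Let $G\subset SO(T)$ be the identity component of the Zariski closure of the Galois image. The Tate classes on the powers $X^n$ are built from divisor classes and $G$-invariant tensors, so describing them amounts to determining $G$.

### Previous results

In characteristic zero, $G$ is given by the Mumford–Tate group (Tankeev, André [A1]). By Zarhin [Z1] it is a product of groups $SO_n$, or of groups $GL_n$, in their standard representations.

In characteristic $p$ the following was known.

* The Tate conjecture holds for divisors on $X$ [MP, KM, IIK1].
* Over finite fields it holds for $X^2$ (Ito–Ito–Koshikawa [IIK1]). It holds for all powers when the Frobenius eigenvalues satisfy no unexpected multiplicative relation [Z2, Mi3].
* The Hodge standard conjecture holds for $X^2$, and for all powers if $X$ is ordinary or $\rho\ge17$ [IIK2].
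* Over function fields, Jiang [Ji] determined $G$ for ordinary $X$, where the answer is as in characteristic zero. To my knowledge, $G$ had not been determined in heights $2,\dots,10$.

Milne [Mi1, Mi2] showed that the Hodge conjecture for CM abelian varieties implies the Tate conjecture for abelian varieties over finite fields, and the Hodge standard conjecture for all abelian varieties. That case of the Hodge conjecture is proved in the preprint [OAI]. A companion manuscript claiming algebraicity of the Kuga–Satake correspondence was withdrawn, and we do not use it.

### New results

For an irreducible constituent $U$ of $T$, let $G_U$ be the image of $G$ in $GL(U)$.

**Theorem A.** *The pairs $(G_U,U)$ are all isomorphic. Either $G_U$ is $SO_n$, $Sp_n$, $SL_n$ or $GL_n$ in its standard representation, or the pair is one of the following.*

| $G_U$ | $G_2$ | $Spin_7$ | $PGL_3$ | $PSp_6$ | $PGL_4$ | $SL_3\otimes SL_3$ | $GSp_6$, $GSO_6$ | $GSp_{10}$, $GSO_{10}$ | $\Lambda^2GL_5$ |
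|---|---|---|---|---|---|---|---|---|---|
| $\dim U$ | 7 | 8 | 8 | 14 | 15 | 9 | 6 | 10 | 10 |

**Theorem B.** *For every odd $p$ there is a K3 surface over a global function field of characteristic $p$ with $\rho=15$ and $G=G_2$.*

The cube of this surface carries a Tate class in $\Lambda^3T$. By [Z1], it is not a Hodge class on the cube of any lift of $X$. So over function fields one cannot lift Tate classes one at a time, as is done in [IIK1]. The substitute uses the Kuga–Satake variety.

A polarization of $X$, with primitive part $P\subset H^2(X)(1)$, gives the following data [MP, KM, IIK1]:

* an abelian variety $A$ over $k$;
* a quadratic Galois module $V$, the orthogonal sum of $P$ and a trivial module;
* an identification $H:=H^1(A)\cong\mathrm{Cl}(V)$, under which the grading and the right multiplications come from $\operatorname{End}(A)\otimes\overline{\mathbb Q}_\ell$, and left multiplication $\kappa\colon V\to\operatorname{End}(H)$ is Galois equivariant.

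Thus the connected monodromy group $G_A$ lies in $GSpin(V)$ and has image $G$ in $SO(V)$. Let $B$ be the largest isogeny factor of $A$ of CM type. It is isogenous to a variety defined over a finite field [Oo], so its connected monodromy group $G_B$ is a Frobenius torus.

**Theorem C.** *The group $G_A$ consists of all $g\in GSpin(V)$ that commute with $\operatorname{End}(A)$ and act on $H^1(B)$ by an element of $G_B$.*

So all Tate classes on products of $X$ and $A$ are generated, under tensor operations, by $\kappa$, divisor classes, and Tate classes of abelian varieties over finite fields. We regard $\kappa|_P$ as a class of codimension two on $X\times A\times A$.

**Corollary D.** *Grant the Hodge conjecture for CM abelian varieties [OAI]. Then the Tate conjecture holds for all $X^m\times A^n$ if and only if $\kappa|_P$ is algebraic. In particular:*

1. *The Hodge conjecture, or just the Lefschetz standard conjecture over $\mathbb C$, implies the Tate conjecture for every power of every K3 surface over every finitely generated field of characteristic $p$.*
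2. *The Tate conjecture holds for all powers of $X$ if $\rho\ge17$.*

**Theorem E.** *Let $X$ be a K3 surface over an algebraically closed field of characteristic $p$ with $\rho\ge11$. The Hodge standard conjecture modulo numerical equivalence holds for every $X^n$ and every ample class. For infinitely many $\ell$, all the standard conjectures hold for all $X^n$.*

Theorems A, B, C and E are unconditional and do not use [OAI]. I do not prove that $\kappa$ is algebraic, so the Tate and Hodge standard conjectures for powers of an arbitrary K3 surface remain open. I also do not prove that every entry of the table occurs.

The proofs draw on several earlier ideas. Frobenius tori are due to Serre. Broe and Jiang [BJ] use the isocrystal structure on the monodromy Lie algebra for abelian fourfolds. Bültel [Bü] constructed abelian varieties with unusual monodromy by deformation. The local–global argument for Theorem E is Ancona's [An]; see [Ag] for its use on powers of abelian varieties.

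## 2. Frobenius weights

By the theorem of Tate, Zarhin and Mori [MB, XII.2.5], $G_A$ is reductive and
$$\operatorname{End}_{G_A}(H)=\operatorname{End}(A)\otimes\overline{\mathbb Q}_\ell.\tag{1}$$
So $G$ is reductive. We have $\dim T\le21$, and $T^G=0$ by the Tate conjecture for divisors. In §§2–3 we assume $T\ne0$.

By Hilbert irreducibility, in Serre's form for compact $\ell$-adic Lie groups, $X$ has a specialization over a global function field with the same Galois image. (If $k$ is finite, use a constant family.) To study the pair $(G,T)$ we may therefore assume that $X$ is the generic fibre of a smooth projective family over a smooth curve $Y$ over a finite field, with connected monodromy group.

There is a closed point $s\in Y$ and a power $F$ of its Frobenius that generates a dense subgroup of a maximal torus $S\subset G$ [Ch, §5]. Say $F$ is the $q$-Frobenius. Evaluation at $F$ identifies $X^*(S)$ with the subgroup of $\overline{\mathbb Q}^\times$ generated by the eigenvalues of $F$. Hence $\Gamma=\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on $X^*(S)$.

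Fix a $p$-adic valuation $v$ of $\overline{\mathbb Q}$, with decomposition group $D\subset\Gamma$. Let $h$ be the height of $X_s$, which is finite since $S\neq1$. Define the *slope* of $\chi\in X^*(S)$ to be $h\,v(\chi(F))/v(q)$.

The nonzero weights of $T$ are the eigenvalues of $F$ on the transcendental cohomology of $X_s$. So [IIK2, Proposition 2.4] gives the first two facts below. The third follows from Kronecker's theorem.

* **(W1)** $\Gamma$ permutes the nonzero weights of $T$ transitively and preserves their multiplicities.
* **(W2)** The weights have slopes $-1,0,1$. Exactly $h$ of them, counted with multiplicity, have slope $1$, and $D$ permutes these transitively.
* **(W3)** A character all of whose $\Gamma$-conjugates have slope $0$ is trivial.

**Lemma 2.1.** *(a) $\Gamma$ preserves the set $\Phi\subset X^*(S)$ of roots of $G$.*

*(b) Fix a $D$-orbit of simple factors of $\operatorname{Lie}G$. If these factors have $R_j$ roots of slope $j$ in total, then $h$ divides $jR_j$.*

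*Proof.* Let $\iota\colon\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_{\ell'}$ be a field isomorphism, with $\ell'=\ell$ or $p$. By Lafforgue and Abe [La, Ab], irreducible lisse Weil sheaves on $Y$ correspond bijectively to irreducible $\ell'$-adic coefficient objects whose Frobenius polynomials match under $\iota$. For $\ell'=p$ these are overconvergent $F$-isocrystals. Semisimple objects are determined by their Frobenius polynomials, so the correspondence respects tensor products.

The second cohomology of the family, twisted by $(1)$, has rational Frobenius polynomials. For $\ell'=\ell$ it therefore corresponds to itself. For $\ell'=p$ it corresponds to the semisimplification $\mathcal E$ of its crystalline analogue, which is overconvergent [Lz].

The two monodromy groups thus have isomorphic representation semirings. So the second is also connected, of the same rank, and the Frobenius torus at $s$ is maximal in it. Moreover $\iota$ identifies the character lattices of the two tori and the sets of irreducible characters of the two groups.

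These data determine the roots. The span of the irreducible characters determines the Weyl group. The orthogonality relations then determine the Weyl density $\prod_{\alpha\in\Phi}(1-e^\alpha)$, and unique factorization recovers $\Phi$. Taking $\ell'=\ell$ proves (a).

Take $\ell'=p$. The object $\mathcal E$ has $\mathbb Q_p$-coefficients. Its monodromy Lie algebra is a canonical subobject of $\operatorname{End}(\mathcal E)\otimes\overline{\mathbb Q}_p$, so it is stable under $D$. The ideal given by a $D$-orbit therefore descends to $\mathbb Q_p$. Its fibre at $s$ is an isocrystal in which the Newton slope $j/h\neq0$ has multiplicity $R_j$. The Dieudonné–Manin classification gives (b). ∎

**Lemma 2.2.** *The nonzero weights of each irreducible constituent of $T$ form a single Weyl orbit. The group $\Gamma$ permutes the isomorphism classes of constituents transitively.*

*Proof.* Consider the positive definite form $\sum_\mu\mu(x)\mu(y)$ on $X_*(S)_{\mathbb R}$, where $\mu$ runs over the weights of $T$. It is invariant under $\Gamma$ and the Weyl group. By (W1), all nonzero weights have the same length for the dual form. In an irreducible representation, a weight as long as the highest weight is conjugate to it. The second assertion now follows from (W1) and Lemma 2.1(a). ∎

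## 3. Proof of Theorem A

The pairs $(G_U,U)$ are isomorphic by Lemma 2.2. If $G$ is a torus then $G_U=GL_1$, so assume it is not.

### Candidates

By Lemma 2.2 there are two possibilities.

* $U$ is a tensor product of a character and minuscule representations of the simple factors.
* $U$ has the weight zero. Then $G_U$ is simple and adjoint, the nonzero weights are its short roots, and $U$ is orthogonal.

If $U$ is not orthogonal, then $U\oplus U^*$ embeds in $T$, so $\dim U\le10$. Otherwise $\dim U\le21$. The standard tables leave these derived groups:

1. $SL_n$, $Sp_n$ and $SO_n$ ($n\neq4$), in their standard representations;
2. $G_2$, $PGL_3$, $PSp_6$, $PGL_4$, $Spin_7$, $Spin_9$, $\Lambda^2SL_5$, in dimensions $7,8,14,15,8,16,10$;
3. $SL_2\otimes SL_b$ ($2\le b\le5$), $SL_2\otimes Sp_b$ ($4\le b\le10$), $SL_2^{\otimes3}$, $SL_2^{\otimes4}$, $SL_3\otimes SL_3$, $Sp_4\otimes Sp_4$.

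### A divisibility condition

Call a constituent *positive* if it has a weight of slope $1$. By (W2), the positive constituents are $D$-conjugate. Fix a positive $U$, with $a$ weights of slope $1$. If there are $N$ positive constituents, counted with multiplicity, then $h=Na$.

Call a simple factor *active* if it has a root of nonzero slope. By (W3), every simple factor is $\Gamma$-conjugate to an active one. Any constituent on which an active factor acts is positive or dual to a positive one. So $G_U$ has an active factor. It has at most two, because $U$ has at most three slopes.

Fix an active factor $\mathfrak s$ of $G_U$. Define:

* $c_j$, the number of roots of $\mathfrak s$ of slope $j$;
* $f$, the size of the $D$-orbit of $\mathfrak s$;
* $e\in\{1,2\}$, the number of factors of $G_U$ in that orbit;
* $r$, the number of positive constituents, with multiplicity, on which $\mathfrak s$ acts nontrivially.

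Counting incidences gives $fr=Ne$. Lemma 2.1(b) says that $Na\mid jfc_j$. Hence
$$ra\mid e\,j\,c_j\qquad\text{for all }j.\tag{2}$$

If $G$ is semisimple, the slopes of $U$ sum to zero, so $U^*$ is also positive. Then $r\ge2$ unless $U$ is orthogonal.

If $G$ is not semisimple, every constituent has nontrivial determinant. By (W3) some constituent has positive total slope, and hence all positive constituents do. So $U^*$ is not positive, and **$U$ has only the slopes $0$ and $1$**.

### Tensor products

Suppose $G_U$ has two active factors. Then $U$ has three slopes, so $G$ is semisimple. Each active tensor factor has two slopes, differing by $1$. Apply (2) with $j=1$.

For an active $SL_2$ we get $ra\mid e$. This excludes:

* $SL_2\otimes SL_b$ with $b\ge3$, where $e=1$ and $r\ge2$;
* $SL_2\otimes Sp_b$ with $b\ge4$, where $e=1$ and $a=b/2$;
* $SL_2^{\otimes3}$ and $SL_2^{\otimes4}$, where $ra\ge4$.

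For $Sp_4\otimes Sp_4$ we have $a=4$ and $c_1=3$, which is also excluded. Only $SO_4=SL_2\otimes SL_2$ and $SL_3\otimes SL_3$ remain.

Suppose $G_U$ has exactly one active factor and $m\ge2$ simple factors. Each factor is conjugate to an active one, so all the tensor factors have the same type $U_1$. Now $e=1$ and $(\dim U_1)^{m-1}$ divides $a$.

* For $SL_3$, no nonzero $jc_j$ is divisible by $3$.
* For $Sp_4$, some $c_j$ with $j\in\{1,2\}$ is odd, so $4\nmid jc_j$.
* For $SL_2$, (2) forces $m=2$ and a root of slope $2$. Then $G$ is semisimple and $G_U=SO_4$.

### Simple derived group

First let $G$ be semisimple. We must exclude $Spin_9$ and $\Lambda^2SL_5$.

For $Spin_9$, the slopes $\frac12(\pm x_1\pm\dots\pm x_4)$ lie in $\{0,\pm1\}$. So $x$ is conjugate to $(1,1,0,0)$ or $(2,0,0,0)$. Then $(a,j,c_j)=(4,1,10)$ or $(8,2,7)$, contradicting (2).

For $\Lambda^2SL_5$, the slopes are $x_i+x_j$ with $\sum x_i=0$. The $x_i$ are congruent modulo $\mathbb Z$, and both $2x_i$ and $5x_i$ are integers. So the $x_i$ are integers, and up to order $x=(1,0,0,0,-1)$. Then $a=3$ and $c_2=1$, contradicting (2).

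Now let $G$ be non-semisimple. Then $U$ is minuscule of dimension at most $10$ and has two slopes. For $Sp_{2g}$, $SO_{2g}$ and $Spin_7$, the pair $(a,c_1)$ is respectively
$$\Big(g,\tfrac{g(g+1)}2\Big),\qquad\Big(g,\tfrac{g(g-1)}2\Big),\qquad(4,5).$$
So (2) forces $g$ to be odd and excludes $Spin_7$. This proves Theorem A. ∎

We record one more consequence. If $G_U=GL_n$ with $n\ge2$, then $c_1=a(n-a)>0$, and (2) gives
$$r\mid n-a.\tag{3}$$

## 4. Proof of Theorem C

Since $\mathrm{Cl}(V)\cong\Lambda^*V$, every invariant exterior form gives an endomorphism of $A$. We show that these forms almost determine $G$.

**Lemma 4.1.** *Let $(G_U,U)$ be a pair from Theorem A.*

*(a) If $U$ is orthogonal, an element of $O(U)$ fixing $(\Lambda^*U)^{G_U}$ pointwise lies in $G_U$.*

*(b) If $U$ is not orthogonal, an element of $GL(U)$ preserving all $G_U$-submodules of all $\Lambda^iU$ is a scalar multiple of an element of $G_U^{\rm der}$.*

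*Proof.* (a) The volume form forces determinant $1$, which settles $SO_n$. The groups $G_2$ and $Spin_7$ are the stabilizers of their usual $3$-form and $4$-form.

For $PGL_n$, an isometry fixing the Cartan $3$-form is an automorphism of $\mathfrak{sl}_n$. For $n=3,4$, the outer automorphism $x\mapsto-{}^tx$ has determinant $-1$.

For $PSp_6$, the quotient $\mathfrak{so}_{14}/\mathfrak{sp}_6$ is irreducible, of dimension $70$. There is an invariant $5$-form, representing the degree five generator of the cohomology of $SU(6)/USp(6)$. Its stabilizer therefore has identity component $PSp_6$, and so lies in the normalizer $PSp_6\times\{\pm1\}$. The element $-1$ does not fix a $5$-form.

(b) This is clear if the derived group is $SL_n$. In the other cases $\mathfrak{sl}(U)/\operatorname{Lie}G_U^{\rm der}$ is irreducible, and some exterior power is reducible:

| $G_U^{\rm der}$ | quotient | reducible power |
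|---|---|---|
| $Sp_n$, $n\ge4$ | $\Lambda^2_0U$ | $\Lambda^2U$ |
| $SO_6$, $SO_{10}$ | $\mathrm{Sym}^2_0U$ | the middle one |
| $\Lambda^2SL_5$ | dimension $75$ | $\Lambda^3U=50\oplus70$ |
| $SL_3\otimes SL_3$ | $\mathfrak{sl}_3\otimes\mathfrak{sl}_3$ | $\Lambda^2U$ |

So the group in question has identity component $\mathbb G_m\cdot G_U^{\rm der}$ and normalizes $G_U^{\rm der}$. Outer automorphisms preserving $U$ exist only in the second and fourth rows. There they exchange the two summands of the indicated power. ∎

Let $G^\sharp\supset G_A$ be the group described in Theorem C. The group $G_A$ contains the scalars, because the Frobenius tori of an abelian variety do. So it suffices to show that the image $g\in SO(V)$ of any element of $G^\sharp$ lies in $G$.

By (1), left multiplication by an element of $\mathrm{Cl}(V)^G$ lies in $\operatorname{End}(A)\otimes\overline{\mathbb Q}_\ell$. Hence
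$$g\text{ fixes }(\Lambda^*V)^G\text{ pointwise}.\tag{4}$$
In particular $g$ is trivial on $V^G=T^\perp$, and we may assume $T\neq0$.

### Step 1. Reduction to scalars

Write $T$ as an orthogonal sum of blocks $T_i$. Each block is either irreducible and orthogonal, or of the form $W\oplus W^*$ with $W,W^*$ isotropic, irreducible and not orthogonal.

By (4), $g$ preserves all these subspaces. For the first kind use the volume form. For the second use the element of $\mathfrak{so}(T)=\Lambda^2T$ acting by $1$ on $W$ and $-1$ on $W^*$.

Since $\operatorname{End}(\Lambda^jW)\subset\Lambda^{2j}T$, the element $g$ also preserves all submodules of $\Lambda^jW$. By Lemma 4.1, $g$ induces an inner automorphism on the image of $G^{\rm der}$ in each block.

Suppose a simple factor $\mathfrak s$ acts nontrivially on two blocks, through maps $\rho_i\colon\mathfrak s\to\Lambda^2T_i$ and $\rho_j\colon\mathfrak s\to\Lambda^2T_j$. Let $(x_\nu),(x^\nu)$ be bases of $\mathfrak s$ dual under the Killing form. Then
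$$\sum_\nu\rho_i(x_\nu)\wedge\rho_j(x^\nu)\in\Lambda^2T_i\otimes\Lambda^2T_j\subset\Lambda^4T$$
is invariant. Since $g$ fixes it, the two induced automorphisms of $\mathfrak s$ agree.

After multiplying $g$ by an element of $G^{\rm der}$, it therefore acts by a scalar $z(U)$ on each chosen irreducible summand $U$. An invariant pairing between distinct summands gives an invariant in $\Lambda^2T$. So $z(U)$ depends only on the isomorphism class of $U$, and $z(U^*)=z(U)^{-1}$.

It remains to show that these scalars come from the centre $Z$ of $G$. Let $n$ be the common dimension of the constituents.

### Step 2. Self-dual constituents

Here $G$ is semisimple and $z(U)=\pm1$. If the constituents have the weight zero, then $G_U$ is adjoint, and Lemma 4.1(a) gives $z(U)=1$.

Otherwise they are minuscule. Let $J$ be a nonempty set of isomorphism classes whose central characters have trivial product. It suffices to prove that $\prod_{U\in J}z(U)=1$ for every such $J$.

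Distinct minuscule dominant weights lie in distinct nonzero classes modulo the root lattice. So $|J|\ge3$. As $\dim T\le21$, the group $G_U$ is then $SL_2$, $SO_4$ or $SO_6$.

For $SL_2$ and $SO_6$, distinct constituents involve distinct simple factors, so no such $J$ exists. For $SO_4$, each $U$ is the tensor product of the standard representations of two factors $\mathfrak{sl}_2$. Each factor must occur an even number of times in $J$. So $\bigotimes_{U\in J}U\subset\Lambda^{|J|}T$ contains a nonzero invariant, and (4) gives the claim.

### Step 3. Constituents that are not self-dual

Write $T=\bigoplus_i(W_i\oplus W_i^*)$. As a left $\mathrm{Cl}(T)$-module, $H$ is a sum of copies of $\Lambda^*(\bigoplus W_i)$. The preimage of $\prod GL(W_i)$ in $GSpin(V)$ acts on this module by the natural action twisted by a character $\varepsilon$. So $H$ contains stable lines with characters $\varepsilon$ and $\varepsilon\det W_i$.

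Every $G_A$-stable line lies in $H^1(B)$. Indeed, by (1) the irreducible constituents of $H^1$ of a simple abelian variety all have the same dimension, and this dimension is $1$ exactly for CM type.

By the definition of $G^\sharp$, some element of $G$ therefore has the same determinant as $g$ on every $W_i$. Since $G=Z^\circ G^{\rm der}$, we can take this element in $Z^\circ$. After dividing by it,
$$z(W)^n=1\quad\text{for every constituent }W.$$

This finishes the proof if $n=1$. It also does so if $G_W^{\rm der}=SL_n$ and distinct pairs $\{W,W^*\}$ involve distinct simple factors. Let $d$ be the number of these pairs up to isomorphism, so that $nd\le10$.

**Suppose $G$ is semisimple.** Two pairs cannot share a factor $SL_n$, so the only remaining case is $G_W=SL_3\otimes SL_3$, with $d=1$. The self-dual module $\mathfrak{sl}_3\otimes\mathfrak{sl}_3$ occurs in $\Lambda^3W$, and hence in $\Lambda^6W$. By (4), $z(W)^3=1$, so $g\in Z$.

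**Suppose $G$ is not semisimple.** If $d=1$, then $Z^\circ$ supplies all scalars. Otherwise $n\le5$, so $G_W=GL_n$ by Theorem A. The remaining case is that of two distinct pairs represented by $W$ and $W'=W\otimes\chi$, with $\chi\ne1$ and $n\ge2$. After conjugating, we may assume $W$ is positive.

The slopes of any constituent form one of the multisets
$$(1^a,0^{n-a}),\qquad(0^{n-a},(-1)^a),\qquad(0^n).$$
By (W3), some conjugate of $\chi$ has nonzero slope. So two of these multisets differ by a nonzero translation, which forces $n=2a$.

Either $W'$ or its dual is positive, so $r\ge2$. By (3), $n=4$, and therefore $d=2$. If $Z^\circ$ has rank two, it supplies all scalars.

If $Z^\circ$ has rank one, then $\det W$ and $\det W'$ lie in a lattice of rank one. They are $\Gamma$-conjugate and distinct, so they are inverse to each other. Thus $\chi^2=(\det W)^{-1}$ and $\Lambda^2W'\cong\Lambda^2W^*$. By (4),
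$$\big(z(W)z(W')\big)^2=1.$$
On the other hand, $Z$ contains the pairs of scalars $(t,t^{-1})$ and $(\sqrt{-1},\sqrt{-1})$. These generate all solutions of this equation. So $g\in G$. ∎

## 5. Proof of Corollary D

The class $\kappa|_P$ is a Tate class, so its algebraicity is necessary. Suppose it is algebraic.

By [OAI] and [Mi2], homological and numerical equivalence agree on abelian varieties over $\bar k$. By Jannsen's theorem, their motives form a semisimple Tannakian category. Let $G_{\rm mot}\subset GL(H)$ be the motivic Galois group of $A$. Its invariant tensors are exactly the linear combinations of algebraic classes.

The adjoint of $\kappa|_P$ for the trace form on $\operatorname{End}(H)$ is algebraic. By the Clifford relation, it is a left inverse of $\kappa|_P$ up to a nonzero scalar. So the projector onto $\kappa(P)$ is algebraic. The complement of $P$ in $V$ acts through $\operatorname{End}(A)\otimes\overline{\mathbb Q}_\ell$, by (1).

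Hence $G_{\rm mot}$ normalizes $\kappa(V)$. It commutes with the grading and the right multiplications, so it lies in $GSpin(V)$. It also commutes with $\operatorname{End}(A)$. By [OAI] and [Mi1], the Tate conjecture holds for the powers of $B$, so $G_{\rm mot}$ acts on $H^1(B)$ through $G_B$.

Theorem C now gives $G_{\rm mot}\subset G_A$. So all Tate classes on powers of $A$ are algebraic. The cohomology of $X$ is the sum of $P$ and three algebraic lines. Applying $\kappa$ and its left inverse gives the result for $X^m\times A^n$.

(1) The polarized surface $X_{\bar k}$ lifts to characteristic zero by Deligne's theorem, and $\kappa$ is the specialization of a Hodge class. That class is motivated, as are all Hodge classes on abelian varieties [A2]. So the Lefschetz standard conjecture over $\mathbb C$ suffices.

(2) If $X$ is supersingular then $T=0$. Otherwise $X_{\bar k}$ lifts with its whole Picard group [LM]. Floccari [Fl] proves that the Kuga–Satake correspondence of a complex K3 surface is algebraic if its rational transcendental space embeds in $\mathbb U^3\oplus\langle-m\rangle$, where $\mathbb U$ is the hyperbolic plane and $m>0$.

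For $\rho\ge17$, the transcendental space embeds in a rational space of signature $(2,3)$. By Meyer's theorem this is $\mathbb U\oplus\langle x,-y,-m\rangle$ with $x,y,m>0$. Adding $\langle-x,y\rangle$ gives the required embedding. Enlarging the transcendental space to $V$ adds only Hodge classes and replaces the Kuga–Satake variety by a power, so $\kappa|_P$ is algebraic. ∎

## 6. Proof of Theorem B

Let $p$ be odd and put $\mathcal O=W(\overline{\mathbb F}_p)$. We construct a $G_2$-form on a Kummer surface and deform the surface together with this form.

### The starting point

Let $X_0$ be the Kummer surface of the product of an ordinary and a supersingular elliptic curve over $\overline{\mathbb F}_p$. It has Picard number $18$. On its four-dimensional transcendental space $T_0$, a suitable power of Frobenius has eigenvalues $\lambda,\lambda,\lambda^{-1},\lambda^{-1}$. The Newton slopes are $\pm\frac12$.

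Choose a primitive polarization $\xi$ of degree prime to $p$. For example, add a $(-2)$-curve to a large $p$-divisible multiple of an ample class and take the primitive generator. We may then take $V=P$.

By [MP], the period map to the integral Shimura variety is étale. Moreover, the negative definite $17$-dimensional space
$$N_0=\xi^\perp\subset\operatorname{NS}(X_0)_{\mathbb Q}$$
is the space of special quasi-endomorphisms of the Kuga–Satake variety $A_0$.

Let $I$ be the $\mathbb Q$-group of self-quasi-isogenies of $A_0$ that preserve the étale and crystalline $GSpin$-structures. By [Ki2, Corollary 2.3.2], $I_{\mathbb Q_\ell}$ is the centralizer in $GSpin$ of a sufficiently divisible power of Frobenius. Let $\mathfrak s$ be the derived Lie algebra of the subgroup of $I$ fixing $N_0$ pointwise.

Then $\mathfrak s$ is a form of $\mathfrak{sl}_2$, acting on $T_0$ as two copies of the standard representation. The same holds in crystalline cohomology, where $\mathfrak s$ acts faithfully and preserves the two mutually dual slope summands.

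By positivity of the Rosati involution, $\mathfrak s_{\mathbb R}$ is compact. So $\mathfrak s$ has a basis $\omega_1,\omega_2,\omega_3$ whose action on $T_0$ satisfies
$$\omega_i^2=-a_i,\qquad\omega_1\omega_2=-\omega_2\omega_1=\omega_3,$$
with $a_i\in\mathbb Q_{>0}$ and $a_3=a_1a_2$.

By Hasse–Minkowski there are orthogonal vectors $e_1,e_2,e_3\in N_0$ with $(e_i,e_i)=-a_i$. Let $N_1$ be their orthogonal complement in $N_0$. In each realization put $V_7=\langle e_1,e_2,e_3\rangle\oplus T_0$. Identify $\omega_i$ with the $2$-form $(\omega_i\,\cdot\,,\cdot)$, and set
$$\varphi=a_3^{-1}e_1\wedge e_2\wedge e_3+\sum_ia_i^{-1}e_i\wedge\omega_i\in\Lambda^3V_7.$$

Over an algebraic closure, put $\hat e_i=e_i/\sqrt{-a_i}$ and $\hat\omega_i=\omega_i/\sqrt{a_i}$, with compatible square roots. Then $\varphi$ is a multiple of the standard $G_2$-form
$$\hat e_1\wedge\hat e_2\wedge\hat e_3-\sum_i\hat e_i\wedge\hat\omega_i.$$
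So its stabilizer $\mathcal G\subset SO(V_7)$ has type $G_2$.

In the Clifford algebra, $\varphi$ is a rational combination of $e_1e_2e_3$ and the $e_i\omega_i$, with the same coefficients in every realization. So it is a single element of $\operatorname{End}(A_0)_{\mathbb Q}$.

### The deformation

Let $M=H^1_{\rm cris}(A_0/\mathcal O)$, with Frobenius $F_0$. Let $L\subset\operatorname{End}(M)$ be the self-dual crystalline lattice in $V$.

Since $F_0$ fixes $\varphi$, the Newton cocharacter of $V_7$ factors through $\mathcal G$. The part $\mathfrak n\subset\operatorname{Lie}\mathcal G$ of negative Newton slope is thus the nilradical of a parabolic subalgebra. As $V_7$ is irreducible, the vectors killed by $\mathfrak n$ are exactly those of slope $-\frac12$.

So each nonzero $u\in\langle e_1,e_2,e_3\rangle_{\mathbb Q}$ is killed only by a proper subspace of $\mathfrak n$. There are countably many such $u$, and $\mathcal O[1/p]$ is uncountable. We can therefore choose $x\in\mathfrak n\cap\mathfrak{so}(L)$ with
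$$xu\neq0\quad\text{for all nonzero }u\in\langle e_1,e_2,e_3\rangle_{\mathbb Q}.\tag{5}$$

On $L$ we have $x^3=0$. Put
$$g(t)=1+tx+\tfrac12t^2x^2\in SO(L)(\mathcal O[[t]]).$$
Since $p$ is odd, $g(t)$ lifts uniquely to $Spin(L)$ with $g(0)=1$.

Give $M[[t]]$ the constant filtration coming from an $\mathcal O$-lift of our point. Give it the Frobenius
$$F=g(t)\circ(F_0\otimes\sigma),\qquad\sigma(t)=t^p.$$
By Faltings's theorem [Fa, §7], [Mo, Theorem 4.4], there is a unique connection making this the filtered Dieudonné crystal of a deformation of $A_0[p^\infty]$ over $\mathcal O[[t]]$.

Every $F$-invariant tensor is horizontal. Indeed, its derivative $y\,dt$ satisfies $y=pt^{p-1}F(y)$, and comparing $t$-adic orders gives $y=0$.

This applies to the tensors defining $GSpin(L)$, which also lie in $\mathrm{Fil}^0$. So the deformation comes from an $\mathcal O[[t]]$-point of the integral Shimura variety [Mo, Proposition 4.9], [Ki1, §§1.5, 2.3]. Reducing modulo $p$ and using the étale period map, we obtain a polarized K3 scheme $\mathcal X$ over $\overline{\mathbb F}_p[[t]]$, with Kuga–Satake scheme $\mathcal A$.

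The tensor $\varphi$ and the elements of $N_1$ are fixed by $F_0$ and by $g(t)$. So they are $F$-invariant and horizontal. By full faithfulness of the Dieudonné functor [dJ], the Serre–Tate theorem and algebraization, they lift to $\operatorname{End}(\mathcal A)_{\mathbb Q}$.

Let $X$ be a model of the generic fibre of $\mathcal X$ over a finitely generated field. Its group $G$ fixes $N_1$ and $\varphi$. Hence $G\subset G_2\subset SO(V_7)$.

### The monodromy group

We claim that $V_7^G=0$. Otherwise the Tate conjecture for divisors gives a nonzero $u\in\langle e_1,e_2,e_3\rangle_{\mathbb Q}$ that lifts to a special quasi-endomorphism of the geometric generic fibre of $\mathcal A$. It extends to $\mathcal A$, since the base is a strictly henselian trait.

Its crystalline realization is an $F$-invariant series $\sum u_mt^m$, with $u_0=u$ and with bounded coefficients in $L[1/p]$. The polynomial $g(t)$ has degree less than $p$ on $L$. Comparing coefficients gives
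$$u_1=xu,\qquad u_{pm}=F_0u_m.$$
So $u_{p^n}=F_0^n(xu)$. By (5), $xu$ is a nonzero vector of slope $-\frac12$, so this sequence is unbounded. This contradiction proves the claim.

Thus $T=V_7$ and $\rho=15$. The constituents of $T$ all have the same dimension. They cannot be seven nontrivial characters, since such characters occur in dual pairs. So $T$ is irreducible, and Theorem A gives $G=G_2$. Specializing as in §2, we may take $k$ to be a global function field. ∎

## 7. Proof of Theorem E

The Lefschetz standard conjecture holds for $X^n$, and positive semidefiniteness on algebraic classes can be checked after specialization. So we may assume that $X$ comes from a sufficiently large finite field. The last assertion will then follow from [Mi3, Theorem 5.4(b)], by which homological and numerical equivalence agree on all $X^n$ for infinitely many $\ell$.

Let $\mathfrak t$ be the numerical transcendental motive, of weight zero. The proof of [IIK2, Lemma 5.5] applies modulo numerical equivalence. It reduces us to showing that $(-1)^n\langle\ ,\ \rangle^{\otimes n}$ is positive definite on $\operatorname{Hom}(\mathbf 1,\mathfrak t^{\otimes n})$ for all $n$.

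### There is at most one relation

Now $\dim T$ is even, hence at most $10$. Let $2d$ be the number of distinct weights and $m$ the rank of the Frobenius torus. If $m=d$, the result is [IIK2, Theorem 5.6]. Assume $m<d$.

By §2, the weights lie on a sphere and on three parallel hyperplanes. So $m=1$ forces $d=1$, and $m=2$ forces $d\le3$. If $d=5$, transitivity gives an element of order $5$ in the image of $\Gamma$ in $GL_m(\mathbb Z)$, so $m\ge4$.

Hence $d\ge3$ and $m=d-1$, and all weights have multiplicity one. By [IIK2, §2 and Theorem 3.10], $E=\operatorname{End}(\mathfrak t)$ is a CM field of degree $2d$, and $X$ lifts to characteristic zero together with $\mathfrak t$ and $E$.

### Reduction to one sign

With complex coefficients, $\mathfrak t=\bigoplus_{i=1}^d(L_i\oplus L_i^{-1})$ for invertible motives $L_i$. Put
$$R=\{\chi\in\mathbb Z^d:L^\chi\cong\mathbf 1\}.$$
This lattice is $\Gamma$-stable. It has rank at most one, since its elements are relations among Frobenius eigenvalues.

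Extend our form to a Hermitian form. The monomials in $\mathfrak t^{\otimes n}$ are mutually orthogonal. Each monomial whose exponent lies in $R$ contributes a line of algebraic classes, on which the form has a sign.

These signs are multiplicative and invariant under permuting factors. They are positive on $L_i\otimes L_i^{-1}$, by the Hodge standard conjecture for $X^2$ [IIK2]. So they define a homomorphism $R\to\{\pm1\}$.

We may assume $R=\mathbb Z\chi\ne0$. Put $n=\sum|\chi_i|$. The summand
$$\mathfrak m=L^\chi\oplus L^{-\chi}\subset\operatorname{Sym}^n\mathfrak t$$
is defined over $\mathbb Q$, because $\{\pm\chi\}$ is $\Gamma$-stable. It is cut out by an element of $E^{\otimes n}$, so it lifts. Its algebraic classes form a definite rational quadratic plane $Q$. We must show that $Q$ is positive.

### Determining the sign

The Betti realization of the lift of $\mathfrak m$ is a polarized Hodge structure of rank one over an imaginary quadratic field $K$. Its types are $(j,-j)$ and $(-j,j)$ for some $j\ge0$.

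If $j>0$, it is isometric to the realization of a summand $\mathfrak m'$ of $\mathfrak t(C\times C)^{\otimes j}$, with the polarization scaled by a positive rational number. Here $C$ is an elliptic curve with CM by $K$. If $j=0$, take $\mathfrak m'=\mathbf 1^2$ with the appropriate positive definite form.

This isometry is an absolute Hodge class [A2]. After a finite extension it is therefore Galois equivariant in every étale realization. By $p$-adic comparison, it also gives an isometry of the crystalline realizations.

If $j>0$, Frobenius acts on $\mathfrak m'$ with finite order, so $C$ has supersingular reduction. In either case the reduction of $\mathfrak m'$ is spanned by algebraic classes. These form a quadratic plane $Q'$, which is positive definite by the Hodge index theorem.

The algebraic classes in $Q$ and $Q'$ span the respective realizations, as their Gram matrices are nondegenerate. So $Q$ and $Q'$ are isometric over $\mathbb Q_\ell$ for all $\ell\neq p$. Taking Frobenius invariants in the crystalline realizations shows that they are also isometric over $\mathbb Q_p$.

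By Hilbert reciprocity, their real Hasse invariants agree. Positive and negative definite planes have different real Hasse invariants. Hence $Q$ is positive definite. ∎
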